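\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[authoryear,square]{natbib}
\setcitestyle{aysep={},notesep={, },semicolon}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\title{\normalfont\LARGE A Short Construction of a Complex Structure on $S^2\times S^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dv}{div}

\begin{document}

\maketitle

\begin{abstract}
We give a short, self-contained proof that $S^2\times S^4$ is a complex
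manifold.  Over a rational elliptic surface we form the threefold $uv=s$,
where $s$ vanishes on two nodal fibres.  We glue its two ends by a translation
of the surface, reglue one smooth torus fibre, and resolve the two double
points.  The result carries a circle action whose orbit space is a homotopy
five-sphere, and this action determines all the invariants in Wall's
classification.  The proof needs no modular period functions, Mumford
construction, multiple fibres or monodromy matrices, and it does not assume
that $S^6$ is complex.
\end{abstract}

\section{Introduction}\label{sec:introduction}

The product of $S^4$ with a closed orientable surface is a hypersurface in
$\RR^7$, so it inherits an almost complex structure from the octonions.
Whether such a product is a complex manifold is a question of
\citet{Calabi1958}.  On $S^2\times S^4$ there are infinitely many homotopy
classes of almost complex structures \citep{GranjaMilivojevic2022}, but an
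integrable structure cannot be compatible with a product of round metrics
\citep{EuhSekigawa2013}.  This case of the question was settled by
\citet{GuoFangLu2026} and by \citet{LiangLiuZhang2026}.  We give a short proof
of their result.

\begin{theorem}\label{thm:main}
There is a compact complex threefold diffeomorphic to $S^2\times S^4$.
\end{theorem}

Both earlier proofs start from the complex six-sphere of \citet{Alpoge2026}.
That threefold is fibred over $\PP^1$ by complex two-tori, with two multiple
fibres and one toric degeneration of Mumford type.  \citet{GuoFangLu2026}
enlarge the period lattice, rebuild the three special fibres, and assemble the
integral homology from these local models.  \citet{LiangLiuZhang2026} take the
six-sphere and its $\CC^*$-action as input.  They blow up the fixed curve,
divide by an involution, and perform a flop.  For the six-sphere itself,
\citet{Engel2026} found a geometric description of the tori: remove the zero
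section from a line bundle on a rational elliptic surface, and divide by a
contracting lift of a translation, chosen to vanish along a nodal fibre.  His
proof then uses Mumford's construction, the two multiple fibres, the integral
monodromy, and the Leray spectral sequence.  Further families of complex
six-spheres, again with a multiple fibre, are given by \citet{Viaclovsky2026}
and \citet{LiuRollenske2026}.

We keep Engel's description of the general fibre and make three changes.
First, we present the quotient by a fundamental domain in a hypersurface
$uv=s$.  This makes sense even where the lift vanishes, so the space is compact
from the start and no degeneration has to be filled in.  Second, we choose a
translation that permutes the components of the only reducible fibre
transitively.  No singular fibre then has to be replaced by a multiple one, and
regluing a single smooth fibre kills the fundamental group.  Third, we compute
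the topology after dividing by a circle action.  Before the regluing, the orbit
space is just the mapping torus of the translation, so the calculation reduces
to the action of one automorphism on the Picard group of a rational surface.

Several other ideas are borrowed.  The use of logarithmic transformations to
kill the fundamental group comes from \citep{Alpoge2026}.  So does the circle
action, whose fixed curve is studied further in \citep{LiangLiuZhang2026}.
Gluing the two ends of a shell by a contraction follows \citet{Kato1978}, and
the small resolution is that of \citet{Atiyah1958}.  Our elliptic pencil is a
special case of the one attached to the Somos-4 recurrence; see
\citep{Hone2005}.  Passing to the orbit manifold of a semifree circle action is
a classical method; see \citep{Levine1973}.  As in both earlier proofs, the
last step is the classification theorem of \citet{Wall1966}.

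\vspace{3pt}

\noindent\textbf{The role of AI in this proof.}
The argument was found and written by Claude, an AI system.

\vspace{3pt}

\noindent\textbf{Paper organization.}
Section~\ref{sec:sketch} states four propositions and deduces
Theorem~\ref{thm:main} from them.  Section~\ref{sec:analytic} builds the
threefold, Section~\ref{sec:topology} finds its fundamental group and homology,
and Section~\ref{sec:classes} treats its cup product and Chern classes.

\section{Proof sketch of the main theorem}\label{sec:sketch}

Coefficients are integral unless stated otherwise.  We begin with a rational
elliptic surface $\pi:S\to\PP^1$, a fibrewise translation $g$, and a line
bundle $L$ such that $g^*L\otimes L^{-1}$ has a section $s$ vanishing on two
nodal fibres.  The hypersurface $uv=s$ in $g^*L\oplus L^{-1}$ has two ends, and
gluing them gives a compact space $X_0$ whose general fibre over $\PP^1$ is a
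complex two-torus.  Each period $\omega\in\ZZ^4$ of one such fibre gives a way
to reglue it, and we call the result $X_\omega$.  The circle acts by
$(u,v)\mapsto(\lambda u,\lambda^{-1}v)$.  Section~\ref{sec:analytic} gives the
details and proves the following statement.

\begin{proposition}[The threefold and its circle action]\label{prop:analytic}
The space $X_\omega$ is compact, and smooth apart from two ordinary double
points.  It has an equivariant resolution $Y_\omega\to X_\omega$ that replaces
each of them by a copy of $\PP^1$ rotated by the circle.  The action on
$Y_\omega$ fixes two disjoint smooth rational curves $\Sigma_1,\Sigma_2$ and is
free elsewhere.  The normal bundle of each $\Sigma_j$ is a sum
$\nu_+\oplus\nu_-$ of line bundles of degree $-1$, on which the circle acts
with weights $1$ and $-1$.
\end{proposition}

The orbit space $X_0/S^1$ is the mapping torus of $g$, and $X_\omega/S^1$ is
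obtained from it by surgery along a three-torus.  A cuspidal fibre of $\pi$
singles out the right surgery.

\begin{proposition}[The orbit space]\label{prop:orbit}
For a suitable $\omega$, the space $X_\omega/S^1$ is simply connected and
$H_2(X_\omega/S^1)=0$.
\end{proposition}

Fix such an $\omega$ and put $Y=Y_\omega$.  The remaining two results use
nothing about $Y$ beyond Propositions~\ref{prop:analytic} and~\ref{prop:orbit}.
The first comes from the homotopy sequence of a circle bundle, and the second
from localization at the fixed curves.

\begin{proposition}[Fundamental group and integral homology]\label{prop:homology}
We have $\pi_1(Y)=1$.  The group $H_i(Y)$ is infinite cyclic for $i=0,2,4,6$
and is zero for odd $i$.
\end{proposition}

\begin{proposition}[Characteristic classes]\label{prop:classes}
We have $c_1(Y)=0$, $c_2(Y)=0$, and $\alpha^3=0$ for every $\alpha\in H^2(Y)$.
\end{proposition}

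\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider closed oriented simply connected smooth six-manifolds with
torsion-free homology and $w_2=0$.  By \citep[Theorem~5]{Wall1966}, two of them
are diffeomorphic if they have the same third Betti number and some isomorphism
of their groups $H^2$ preserves the triple cup product and the pairing with
$p_1$.  For $Y$, Propositions~\ref{prop:homology} and~\ref{prop:classes} give
$H^2\cong\ZZ$, $b_3=0$, zero triple product, $w_2=c_1\bmod2=0$, and
$p_1=c_1^2-2c_2=0$.  The same holds for $S^2\times S^4$.
\end{proof}

\section{The analytic construction}\label{sec:analytic}

\subsection{The elliptic surface}

For an elliptic fibration we write $E$ for a smooth fibre or its class.

\begin{lemma}[The surface and its translation]\label{lem:surface}
There are a smooth projective rational surface $S$, an elliptic fibration
$\pi:S\to\PP^1$ with a section $P_0$, and an automorphism $g$ of $S$ acting by
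a translation on each smooth fibre, with the following properties.
\begin{enumerate}
\item Among the fibres are a cuspidal rational curve $C_0$ and two nodal
rational curves $C_1,C_2$, all reduced and irreducible.
\item The group $H_2(S)/(g_*-1)H_2(S)$ is infinite cyclic, generated by $P_0$.
\item There is a holomorphic line bundle $L$ with $L\cdot E=0$ and
$g^*L\otimes L^{-1}\cong\cO_S(C_1+C_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The fibration.}
On $(\CC^*)^2$ put
\[
 \pi=3xy-4x-4y-\frac1{xy}.
\]
Compactify $(\CC^*)^2$ to the smooth toric surface whose rays, in cyclic order,
are the eight vectors $(a_i,b_i)$ below.  Its boundary is an anticanonical
cycle of curves $\Theta_i$, $i\in\ZZ/8$, and $x,y$ have orders $a_i,b_i$ along
$\Theta_i$.  The last row collects the terms of $\pi$ that have a pole along
$\Theta_i$.  All these poles are simple.
\[
\renewcommand{\arraystretch}{1.3}
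\begin{array}{c|cccccccc}
 i&0&1&2&3&4&5&6&7\\ \hline
 a_i&-1&0&1&2&1&0&-1&-1\\
 b_i&0&-1&-1&-1&0&1&2&1\\
 &x(3y-4)&y(3x-4)&-4y&-\frac{4xy^2+1}{xy}&-\frac1{xy}&-\frac1{xy}
 &-\frac{4x^2y+1}{xy}&-4x
\end{array}
\]
Exactly one monomial of $\pi$ has a pole along both $\Theta_i$ and
$\Theta_{i+1}$, so the zero curve of $\pi$ avoids the corners.  The functions
$y,xy^2,x^2y,x$ are coordinates on $\Theta_0,\Theta_3,\Theta_6,\Theta_1$
respectively.  Hence the zero curve meets each of these four curves once,
transversally, and misses the other $\Theta_i$.  Let $S$ be the blow-up of the
four intersection points, and keep the name $\Theta_i$ for the strict
transforms.  Then $\pi$ is a morphism on $S$, and the exceptional curves are
sections $P_0,\dots,P_3$, numbered so that $P_j$ meets $\Theta_{3j}$.  The
fibre $\pi^*(\infty)=\sum\Theta_i$ is reduced, connected and anticanonical.  By
adjunction, $\pi$ is a relatively minimal elliptic fibration.

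\smallskip
\noindent\emph{The singular fibres.}
The map $\pi$ is a submersion along each section, so its critical points over
$\CC$ lie in $(\CC^*)^2$.  The critical scheme there is
\[
 x=y,\qquad 3x^4-4x^3+1=(x-1)^2(3x^2+2x+1)=0.
\]
Thus there are three critical points, with Milnor numbers $2,1,1$.  Their
critical values are distinct, namely $-6$ and $-16x-2$ for the two nonreal
roots $x$.  So one fibre has a cusp as its only singularity, and two have a
node as their only singularity.  By Kodaira's list
\citep[Section~V.7]{BHPV2004}, these fibres are irreducible rational curves.
This proves (1).

\smallskip
\noindent\emph{The translation.}
The table gives
\begin{equation}\label{eq:divisors}
 \dv(x)=-P_0+2P_1-P_2+\sum a_i\Theta_i,\qquad
 \dv(y)=-P_1+2P_2-P_3+\sum b_i\Theta_i.
\end{equation}
On the generic fibre, therefore, $P_1-P_0\sim P_2-P_1\sim P_3-P_2$.  Let $g$ be
translation by this class.  It extends to an automorphism of $S$ by uniqueness
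of the relatively minimal model \citep[Section~III.8]{BHPV2004}, and
$g(P_j)=P_{j+1}$ for $j=0,1,2$.  It follows that $g(\Theta_0)=\Theta_3$ and
$g(\Theta_3)=\Theta_6$.  The only symmetry of an octagon that does this is
rotation by three steps, so $g$ permutes the $\Theta_i$ transitively.

The curves $\Theta_i$ and $P_j$ generate $\Pic(S)=H_2(S)$, since their
complement is $(\CC^*)^2$.  Modulo the image of $g_*-1$, all the $P_j$ become
equal, and so do all the $\Theta_i$.  As $\sum a_i=1$, the relation
$\dv(x)\sim0$ in \eqref{eq:divisors} becomes $\Theta_0=0$.  The quotient is
therefore generated by $P_0$, and intersection with $E$ maps it isomorphically
onto $\ZZ$.  This proves (2).

Since $E\cdot E=0$, it also shows that $E$ lies in the image of $g_*-1$, which
is the image of $g^*-1$.  Choose $L$ with $g^*L=L+2E$ in $\Pic(S)$.  Squaring
both sides gives $L\cdot E=0$, which proves (3).
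\end{proof}

\subsection{The hypersurface and the gluing of its ends}

Fix a Hermitian metric on $L$, and give $g^*L$ and $L^{-1}$ the induced
metrics.  Let $s$ be a section of $g^*L\otimes L^{-1}$ with divisor $C_1+C_2$,
scaled so that $|s|<1/4$ on $S$.  Put
\[
 Z=\bigl\{(p,u,v):\ p\in S,\ u\in L_{g(p)},\ v\in L_p^{-1},\
 uv=s(p),\ |u|<2,\ |v|<2\bigr\}.
\]
The open subsets $\{|u|>1/2\}$ and $\{|v|>1/2\}$ are disjoint.  The first is
mapped by $u$, and the second by $v^{-1}$, biholomorphically onto
$\{w\in L:1/2<|w|<2\}$.  Let $X_0$ be obtained from $Z$ by identifying the two
subsets through these maps.  Topologically, $X_0$ is the compact set
\[
 K=\{(p,u,v)\in Z:\ |u|\le1,\ |v|\le1\}
\]
with its boundary components $\{|u|=1\}$ and $\{|v|=1\}$ glued by a
homeomorphism covering $g$.  Hence $X_0$ is a compact Hausdorff complex space.
Because $\pi\circ g=\pi$, the map $(p,u,v)\mapsto\pi(p)$ descends to a
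holomorphic map $X_0\to\PP^1$.

The circle action $\lambda\cdot(p,u,v)=(p,\lambda u,\lambda^{-1}v)$ respects
the gluing.  On $X_0$ it fixes the locus $\{u=v=0\}\cong C_1\sqcup C_2$ and is
free elsewhere.  The singular points of $X_0$ are given by $u=v=s=ds=0$, so
they are the nodes of $C_1$ and $C_2$.  Near each of them, in local
trivializations of the line bundles and suitable coordinates $\xi,\eta$ on $S$,
the equation of $X_0$ is
\begin{equation}\label{eq:node}
 uv=\xi\eta.
\end{equation}

\subsection{Regluing a smooth fibre}\label{sec:regluing}

Choose a small closed disc $D\subset\PP^1$ about $\pi(C_0)$, containing no
other critical value, such that $\pi^{-1}(D)$ deformation retracts onto $C_0$.
Let $\Delta=\{|t|\le1\}$ be a coordinate disc of regular values of $\pi$ that
meets $D$ only at the boundary point $t=1$.  (The disc $D$ is used only in
Lemma~\ref{lem:period}.)  Let $U\supset\Delta$ be a slightly larger open disc
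of regular values.

\begin{lemma}[The torus fibres]\label{lem:tori}
Over $U$, the space $X_0$ is the quotient of $U\times\CC^2$ by a family of
lattices with a holomorphically varying basis.  The circle acts by translation
along the real line spanned by one of the basis vectors.
\end{lemma}

\begin{proof}
We follow \citep[Section~2]{Engel2026}.  Write
$S_U=\pi^{-1}(U)=(U\times\CC)/\langle1,\tau(t)\rangle$, so that $g$ is
translation by a holomorphic function $q(t)$.  Let $L^\times$ be the complement
of the zero section in $L|_{S_U}$.  Multiplication by $s$ is an automorphism
$\phi$ of $L^\times$ that covers $g$ and satisfies $|\phi(w)|<|w|/4$.  If we
put $w=v^{-1}$, then $u=\phi(w)$.  Over $U$, the set $K$ thus becomes the
fundamental domain $\{|\phi(w)|\le1\le|w|\}$, and the gluing becomes
$w\sim\phi(w)$.  Hence $X_0|_U=L^\times/\langle\phi\rangle$.

Since $L\cdot E=0$, the bundle $L|_{S_U}$ is the exponential of a class in
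$H^1(S_U,\cO)=H^0(U,R^1\pi_*\cO)$.  This $\cO(U)$-module is generated by the
cocycle $1\mapsto0$, $\tau\mapsto1$, whose class is nonzero on every fibre.  So
$L|_{S_U}$ has multipliers $1$ and $e^{2\pi i\mu(t)}$ with $\mu$ holomorphic.
That is,
\[
 L^\times=(U\times\CC^2)/\langle(1,0),\,(\tau,\mu),\,(0,1)\rangle,
\]
where $e^{2\pi iz_2}$ is the linear coordinate on the fibres of $L$.  Both
$\phi$ and translation by $(q,0)$ are fibrewise linear lifts of $g$.  Their
ratio is a nowhere vanishing holomorphic function on $S_U$, so it has the form
$e^{2\pi i\beta(t)}$.  Thus $\phi$ is translation by $(q,\beta)$.  The four
vectors $(1,0),(\tau,\mu),(0,1),(q,\beta)$ are linearly independent over $\RR$
because the fibres of $X_0$ are compact.  The circle acts along $\RR(0,1)$.
\end{proof}

For $\omega\in\ZZ^4$, let $\omega(t)$ be the corresponding combination of the
basis vectors.  The formula
\begin{equation}\label{eq:twist}
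 \psi(t,z)=\Bigl(t,\ z+\frac{\log t}{2\pi i}\,\omega(t)\Bigr)
\end{equation}
defines an automorphism of $X_0|_{U\setminus\{0\}}$, since a change of branch
adds a period.  It commutes with the circle action.  Let $X_\omega$ be obtained
by attaching $X_0|_U$, by means of $\psi$, to the complement in $X_0$ of the
fibre $t=0$.  This is a logarithmic transformation of multiplicity one.
Locally over $\PP^1$, the space $X_\omega$ is equivariantly isomorphic to
$X_0$.  In particular it is Hausdorff and compact, and it has the same fixed
curves and singular points.

\subsection{The small resolution}

\begin{proof}[Proof of Proposition~\ref{prop:analytic}]
Near each double point \eqref{eq:node}, replace $X_\omega$ by the closure of
the graph of the meromorphic function $r=u/\xi=\eta/v$.  This replaces the
point by a copy of $\PP^1$ and changes nothing else.  Call the resulting
compact space $Y_\omega$.  With $r'=1/r$, the new curve is covered by two
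smooth charts:
\begin{equation}\label{eq:charts}
 (\xi,r,v),\quad u=r\xi,\ \ \eta=rv;
 \qquad\qquad
 (\eta,u,r'),\quad v=r'\eta,\ \ \xi=r'u.
\end{equation}
In both charts the circle acts with weights $(0,1,-1)$.  It therefore rotates
the new curve, fixes the $\xi$-axis of the first chart and the $\eta$-axis of
the second, and is free elsewhere.  The two axes are disjoint and map onto the
two branches of $C_j$.  So the fixed curve over $C_j$ is its normalization
$\Sigma_j\cong\PP^1$.

Split the normal bundle of $\Sigma_j$ into its weight spaces $\nu_\pm$.  The
derivative of $u$ along $\Sigma_j$ maps $\nu_+$ to the pullback of $g^*L$,
which has degree $L\cdot E=0$.  Away from the node, $u$ and $v$ are normal
coordinates, so this map is an isomorphism there.  By \eqref{eq:charts} it is
also an isomorphism in the second chart, and it has a simple zero at $\xi=0$ in
the first.  Hence $\deg\nu_+=-1$.  The same argument with $v$ and $L^{-1}$, and
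with the charts exchanged, gives $\deg\nu_-=-1$.
\end{proof}

\section{Fundamental group and integral homology}\label{sec:topology}

\subsection{The orbit space}

Write $N_\omega=X_\omega/S^1$.  For fixed $p$, the circle orbits in
$\{uv=s(p)\}$ are classified by the real number $|u|-|v|$.  Therefore
\[
 (p,u,v)\longmapsto\Bigl(p,\ \frac{|u|-|v|}{1-|s(p)|}\Bigr)
\]
induces a homeomorphism $K/S^1\cong S\times[-1,1]$, under which the gluing is
$(p,1)\sim(g(p),-1)$.  Thus $N_0$ is the mapping torus of $g$.  By the
\emph{degree} of a loop in $N_0$ we mean its winding number around the base
circle of this mapping torus.  Since $H_1(S)=0$, the Wang sequence and
Lemma~\ref{lem:surface}(2) give
\begin{equation}\label{eq:H2-mapping-torus}
 H_2(N_0)=\ZZ[P_0].
\end{equation}

Let $W$ be the part of $N_0$ over the complement of the interior of $\Delta$.
It is the mapping torus of $g$ on a deformation retract of $S\setminus E$.  As
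$S$ is simply connected, $\pi_1(S\setminus E)$ is normally generated by a
meridian of $E$, and this meridian bounds a disc in the section $P_0$.  So
$S\setminus E$ is simply connected, and
\begin{equation}\label{eq:pi1-W}
 \deg:\pi_1(W)\longrightarrow\ZZ\quad\text{is an isomorphism.}
\end{equation}

Real coordinates with respect to the basis in Lemma~\ref{lem:tori} identify the
part of $N_0$ over $\Delta$ with $\Delta\times T$, where $T=\RR^3/\ZZ^3$.  We
regard $T$ as the fibre over $t=1$.  Let $\gamma\in H_1(T)=\ZZ^3$ be the image
of $\omega\in\ZZ^4$; every class $\gamma$ occurs.  By \eqref{eq:twist},
\begin{equation}\label{eq:surgery}
 N_\omega=W\cup_\psi(\Delta\times T),\qquad
 \psi(e^{2\pi i\theta},z)=(e^{2\pi i\theta},z+\theta\gamma).
\end{equation}
The boundary $\partial W=\partial\Delta\times T$ is a four-torus, so
$H_2(\partial W)=\bigwedge^2H_1(\partial W)$.  Let $m$ be the class of
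$\partial\Delta\times\{0\}$.  It bounds a disc in $N_0$, so it has degree zero.
The map $\psi_*$ fixes $H_1(T)$ and sends $m$ to $m+\gamma$.

\begin{lemma}[Choice of the period]\label{lem:period}
There is a class $\gamma\in H_1(T)$ of degree $\pm1$ such that
$\gamma\wedge c$ maps to zero in $H_2(W)$ for every $c\in H_1(T)$.
\end{lemma}

\begin{proof}
Let $V$ be the part of $N_0$ over the disc $D$, so that $T\subset V\subset W$.
Take for $E$ the fibre of $\pi$ over $t=1$.  The cuspidal curve $C_0$ is
homeomorphic to $S^2$ and is homologous to $E$ in $\pi^{-1}(D)$.  Since $V$ is
the mapping torus of $g$ on $\pi^{-1}(D)\simeq C_0$, and $g$ preserves $[E]$,
the Wang sequence shows that $H_2(V)$ is infinite cyclic, generated by $[E]$.
By Poincar\'e duality in $T$, the homomorphism $H_2(T)\to H_2(V)$ has the form
\[
 \sigma\longmapsto(\sigma\cdot\gamma)[E]
\]
for some $\gamma\in H_1(T)$.  Taking $\sigma=[E]$ gives $[E]\cdot\gamma=1$.  As
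$E$ is a fibre of the projection of $T$ to the base circle, $\gamma$ has degree
$\pm1$.  Finally $(\gamma\wedge c)\cdot\gamma=0$, so $\gamma\wedge c$ vanishes
already in $H_2(V)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:orbit}]
For any $\omega$, excision in \eqref{eq:surgery} gives
$H_k(N_\omega,W)\cong H_{k-2}(T)$.  The exact sequence of the pair reads
\[
 H_1(T)\xrightarrow{\ c\,\mapsto\,(m+\gamma)\wedge c\ }H_2(W)
 \longrightarrow H_2(N_\omega)\longrightarrow\ZZ
 \xrightarrow{\ 1\,\mapsto\,m+\gamma\ }H_1(W).
\]
First take $\omega=0$, so that $\gamma=0$.  The sphere $P_0$ meets
$\Delta\times T$ in a section over $\Delta$, so the third arrow sends $[P_0]$
to a generator.  By \eqref{eq:H2-mapping-torus} that arrow is injective.  Hence
$c\mapsto m\wedge c$ maps $H_1(T)$ onto $H_2(W)$.

Now let $\omega$ be a lift of the class $\gamma$ in Lemma~\ref{lem:period}.  By
that lemma the first arrow is unchanged, so it is still surjective.  The last
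arrow is injective because $m+\gamma$ has degree $\pm1$.  Therefore
$H_2(N_\omega)=0$.  By van Kampen's theorem, $\pi_1(N_\omega)$ is the quotient
of $\pi_1(W)$ by the loop $m+\gamma$, and this quotient is trivial by
\eqref{eq:pi1-W}.
\end{proof}

\subsection{The circle bundle}

\begin{proof}[Proof of Proposition~\ref{prop:homology}]
Put $B=Y/S^1$ and $\Sigma=\Sigma_1\sqcup\Sigma_2$.  The map $B\to N_\omega$
collapses each of two disjoint arcs to a point; the arcs are the orbit spaces
of the exceptional curves.  Invariant tubular neighbourhoods of these curves
give mapping cylinder neighbourhoods of the arcs, so the collapse is a homotopy
equivalence \citep[Example~0.15 and Proposition~0.17]{Hatcher2002}.  Thus $B$
is simply connected and $H_2(B)=0$.

The map $(a,b)\mapsto(ab,|a|^2-|b|^2)$ identifies $(\nu_+\oplus\nu_-)/S^1$ with
the real vector bundle $(\nu_+\otimes\nu_-)\oplus\RR$.  Hence $B$ is a closed
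five-manifold containing $\Sigma$ as a submanifold of codimension three.
Moreover, the principal circle bundle $Y\setminus\Sigma\to B\setminus\Sigma$
restricts to a Hopf bundle $S^3\to S^2$ on a small sphere linking either
$\Sigma_j$.

By general position, $B\setminus\Sigma$ is simply connected.  Poincar\'e
duality gives $H_3(B)\cong H^2(B)=0$.  The Hurewicz theorem, the sequence of
the pair, and the Thom isomorphism now give
\[
 \pi_2(B\setminus\Sigma)\cong H_2(B\setminus\Sigma)
 \cong H_3(B,B\setminus\Sigma)\cong\ZZ^2,
\]
with the two linking spheres as a basis.  The homotopy sequence of the circle
bundle is therefore
\begin{equation}\label{eq:homotopy-sequence}
 0\longrightarrow\pi_2(Y\setminus\Sigma)\longrightarrow\ZZ^2
 \xrightarrow{\ (\pm1,\pm1)\ }\ZZ
 \longrightarrow\pi_1(Y\setminus\Sigma)\longrightarrow1.
\end{equation}
Since $\Sigma$ has real codimension four in $Y$, removing it changes neither
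$\pi_1$ nor $\pi_2$.  So $Y$ is simply connected and $H_2(Y)\cong\ZZ$.

A closed manifold with a circle action has the same Euler characteristic as its
fixed set.  Thus $4=\chi(Y)=2+2b_2(Y)-b_3(Y)$, and $b_3(Y)=0$.  As $H_2(Y)$ is
free, the universal coefficient theorem gives $H^1(Y)=H^3(Y)=0$ and
$H^2(Y)\cong\ZZ$.  By Poincar\'e duality, $H_5(Y)=H_3(Y)=0$ and
$H_4(Y)\cong\ZZ$.
\end{proof}

\begin{remark}
The proof of Lemma~\ref{lem:surface} also provides a line bundle $L$ with
$L\cdot E=0$ and $g^*L\otimes L^{-1}\cong\cO_S(C_1)$.  With this choice there
is one double point and one fixed curve, and the proof of
Proposition~\ref{prop:orbit} is unchanged.  In \eqref{eq:homotopy-sequence} the
group $\ZZ^2$ becomes $\ZZ$, so $\pi_1(Y)=\pi_2(Y)=0$, while $\chi(Y)=2$.
Wall's theorem then identifies $Y$ with $S^6$, which recovers the existence
theorem of \citet{Alpoge2026}.
\end{remark}

\section{Characteristic classes}\label{sec:classes}

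We use equivariant cohomology with rational coefficients, a module over
$H^*(BS^1;\QQ)=\QQ[\epsilon]$.  Since $Y$ has no cohomology in odd degrees,
$H^*_{S^1}(Y)$ is a free module, and its quotient by $\epsilon$ is
$H^*(Y;\QQ)$.  The localization theorem \citep[Section~3]{AtiyahBott1984} makes
two assertions.  First, the kernel of restriction to the fixed set is a torsion
module, so here it is zero.  Second, for $\kappa\in H^*_{S^1}(Y)$,
\begin{equation}\label{eq:localization}
 \int_Y\kappa=\sum_{j=1}^2\int_{\Sigma_j}\frac{\kappa|_{\Sigma_j}}{e_j},
\end{equation}
where $e_j$ is the equivariant Euler class of the normal bundle of $\Sigma_j$.

\begin{proof}[Proof of Proposition~\ref{prop:classes}]
Write $H^*_{S^1}(\Sigma_j)=\QQ[\epsilon,h]/(h^2)$, where $h$ is the class of a
point.  By Proposition~\ref{prop:analytic},
$e_j=(\epsilon-h)(-\epsilon-h)=-\epsilon^2$, and the total equivariant Chern
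class of $Y$ restricts on each $\Sigma_j$ to
\[
 (1+2h)(1+\epsilon-h)(1-\epsilon-h)=1-\epsilon^2-2h\epsilon^2.
\]
Restriction is injective, so the first two equivariant Chern classes of $Y$ are
$0$ and $-\epsilon^2$.  Setting $\epsilon=0$ shows that $c_1(Y)$ and $c_2(Y)$
vanish rationally.  They vanish integrally because $H^*(Y)$ is torsion free.

Lift $\alpha$ to $\widetilde\alpha\in H^2_{S^1}(Y)$.  After subtracting a
multiple of $\epsilon$, we may assume that $\widetilde\alpha|_{\Sigma_1}$ is a
multiple of $h$, and so has square zero.  Write
$\widetilde\alpha|_{\Sigma_2}=a\epsilon+bh$ with $a,b\in\QQ$.  Then
\eqref{eq:localization} gives
\[
 \int_Y\widetilde\alpha^{\,2}=-\frac{2ab}{\epsilon},
 \qquad
 \int_Y\alpha^3=\int_Y\widetilde\alpha^{\,3}=-3a^2b.
\]
The first integral is zero because its integrand has degree four.  Hence
$ab=0$, and therefore $\alpha^3=0$.
\end{proof}

\end{document}
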